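\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sfF}{\mathsf{F}}
\newcommand{\sfG}{\mathsf{G}}
\newcommand{\wt}{\mathsf{w}}
\newcommand{\vv}{\mathrm{v}}
\newcommand{\Mgn}{\overline{\mathcal{M}}}
\newcommand{\ft}{\operatorname{ft}}
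\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\vir}{\mathrm{vir}}

\begin{document}
\title{A mirror theorem for arbitrary families of toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a mirror theorem for smooth morphisms $E\to B$ of smooth projective varieties that have a toric fiber. The family need not be locally trivial, and no vector bundle or group action is assumed. After a finite \'etale base change, a linear transformation built from the curves in the fibers identifies the Givental cone of $E$ with a product of cones of $B$. It also matches the Gromov-Witten classes in every genus. For fiberwise GIT quotients with projective fibers we compute the transformation and recover Koto's mirror theorem.
\end{abstract}

\maketitle
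\tableofcontents

\section{Introduction}

A mirror theorem for a smooth projective variety $E$ constructs points on its Givental cone $\cL_E$ from simpler data, and so computes its genus-zero Gromov-Witten invariants. When $E$ is fibered over $B$, the natural data are the invariants of $B$ and the geometry of the fibers.

For toric fibers, such theorems are known when $E$ is a fiberwise GIT quotient of a vector bundle $V=\bigoplus_iV_i$ by a torus. Brown \cite{Brown} treated line bundles $V_i$, and Coates, Givental and Tseng \cite{CGT} extended his result to all genera. Iritani and Koto \cite{IK} treated arbitrary projective bundles. Koto \cite{Koto} then proved in general that, if $V^\vee$ is globally generated, a discrete Fourier transform sends the equivariant cone of $V$ into $\cL_E$. There is an analogue for flag bundles \cite{CK}. In higher genus, the invariants of $\PP(V)$ are determined by those of $B$ and by $c(V)$ \cite{Fan}, and $\PP(V)$ inherits the Virasoro constraints from $B$ \cite{OAI}.

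All these results start from a vector bundle and a group action. A family of toric manifolds need not have a structure group. For example, let $\mathbb F_1$ be the first Hirzebruch surface, blow up the diagonal in $\mathbb F_1\times\mathbb F_1$, and project to one factor. Every fiber is a smooth toric surface. The general fiber is del Pezzo, while the fibers over the exceptional curve contain a $(-2)$-curve.

We call a smooth morphism $\pi\colon E\to B$ of smooth connected projective varieties a \emph{toric fibration} if at least one fiber $X$ is a toric variety. Let $Q$ be the Novikov variable of $B$, let $q$ record degrees against relatively ample divisors, and let $\tau$ be a formal bulk parameter on $E$. If the quantum cohomology of $X$ is semisimple at $(q,\tau)$, we attach the following objects to $\pi$.
\begin{itemize}
\item The primitive idempotents of the fibers form a finite \'etale cover $\Sigma\to B$, and $H^*(E)\cong H^*(\Sigma)$ after extension of scalars.
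\item The rational curves in the fibers define a quantum differential equation. Its solution $M^\vv$ at $z=\infty$ and its formal solution $\Upsilon$ at $z=0$ are $H^*(B)$-linear operators.
\item Counts of sections of $\pi$ over surfaces define a character $\chi$ of $H_2(\Sigma,\Z)$.
\end{itemize}
We multiply the Novikov variable of $\Sigma$ by $\chi$, and we write $M_E$ and $M_\Sigma$ for the fundamental solutions of $E$ and $\Sigma$.

\begin{theorem}[Lemma \ref{lem:toric} and Theorem \ref{thm:main}]\label{thm:intro}
Let $\pi\colon E\to B$ be a toric fibration. Assume that the quantum cohomology of $X$ is semisimple at $(q,\tau)$; this holds for generic parameters if the monodromy on $H^2(X)$ is trivial.
\begin{itemize}
\item[$(1)$] The transformation $\sfF=\Upsilon^{-1}(M^\vv)^{-1}$ identifies $\cL_E$ with $\cL_\Sigma$. More precisely, there are an invertible formal change of variables $\sigma=\sigma(\theta)$ and an invertible power series $L(z)$ with
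\[
(M^\vv)^{-1}M_E(\tau+\theta)\,L=\Upsilon\,M_\Sigma(\sigma).
\]
\item[$(2)$] In every genus, Givental's action of $L$ takes the Gromov-Witten classes of $E$ at $\tau+\theta$ to those of $\Sigma$ at $\sigma$, normalized as in Section \ref{subsec:leading}.
\end{itemize}
\end{theorem}

For trivial monodromy, $\Sigma$ consists of one copy of $B$ for each idempotent $e_c$. Part (1) then says that
\[
M^\vv\sum_c\Upsilon(e_c)\cup\pi^*J_B(\sigma_c)\big|_{Q^d\to\chi_c(d)Q^d}
\]
is an $I$-function for $E$, in the sense of Section \ref{subsec:cones}.

\begin{remark}
The monodromy of a toric fibration is finite, and rational curves lift to \'etale covers. So the theorem gives the genus-zero invariants of \emph{every} toric fibration. It also applies directly to some families with monodromy. For a smooth family of quadric surfaces, $\Sigma$ is the union of two copies of $B$ and the double cover of rulings.
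\end{remark}

\begin{corollary}\label{cor:intro}
In the situation of Theorem \ref{thm:intro}, the descendant invariants of $E$ in all genera can be computed from those of $\Sigma$, the genus-zero invariants of $E$ in fiber classes, and $\chi$.
\end{corollary}

For GIT quotients all the data are explicit.

\begin{theorem}[Theorem \ref{thm:git}]
Let $E$ be a fiberwise toric quotient of $\bigoplus_iV_i$ with projective fibers. Then $\sfF$ takes the discrete Fourier transform $\widehat f$ of a function $f$ to the stationary phase expansions of its continuous Fourier transform. Hence $\widehat f$ lies on $\cL_E$ if and only if these expansions lie on $\cL_B$. In particular, Theorem \ref{thm:intro} implies \cite[Theorem 1.1]{Koto} for projective fibers.
\end{theorem}

\begin{remark}
We do not treat the non-proper fibers allowed in \cite{Koto}. For a general toric fibration, the fiber-class invariants and $\chi$ are inputs, and we have no hypergeometric formula for them.
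\end{remark}

Torus localization is not available here, and the proof rests on the grading. The virtual class of stable maps to $E$ is pulled back from that of $B$. As a result, the theory of $E$ is a filtered deformation of the theory of $\Sigma$. After the action of $L$ it splits into blocks. The dimension axiom then forces each block to be graded, so the deformation is trivial. The use of homogeneity follows Givental and Teleman \cite{Giv01,Teleman}. The use of Birkhoff factorization follows \cite{IK,HYZZ}. The character $\chi$ is a form of the Seidel representation \cite{Seidel,McDuff}, and we use symplectic Gromov-Witten theory to construct it.

Section \ref{sec:GW} collects facts on cohomological field theories. Section \ref{sec:fib} defines $\Sigma$ and $\Upsilon$. Section \ref{sec:sections} defines $\chi$ and finds the leading term of the theory of $E$. Section \ref{sec:main} proves the main theorem, and Section \ref{sec:git} treats GIT quotients.

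\section{Gromov-Witten theory}\label{sec:GW}

Odd cohomology is included throughout, with Koszul signs understood. We write $\deg$ for the operator of complex degree.

\subsection{Field theories and Givental cones}
Let $\Lambda$ be a supercommutative $\C$-algebra and $H$ a finite free $\Lambda$-module with a perfect pairing $\eta$. A \emph{cohomological field theory} (CohFT) is a system of symmetric maps
\[
\Omega_{g,n}\colon H^{\otimes n}\to H^*(\Mgn_{g,n})\otimes\Lambda\qquad(n\geq1,\ 2g-2+n>0)
\]
satisfying the gluing axioms. Its product is given by $\eta(a\star b,c)=\Omega_{0,3}(a,b,c)$. A \emph{unit} is an identity $1$ for $\star$ such that $\Omega_{g,n+1}(a,1)=\ft^*\Omega_{g,n}(a)$, where $\ft$ forgets the last point. Since $\ft^*$ is injective, omitting $n=0$ loses nothing.

A series $a(z)\in H[\![z]\!]$ is inserted at the $i$-th point by setting $z=-\psi_i$. Put
\[
(\iota_v\Omega)(a)=\ft_*\Omega(a,v),\qquad
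(T\Omega)(a)=\sum_{m\geq0}\frac1{m!}(\ft_m)_*\Omega(a,T,\dots,T).
\]
When the sum converges, $T\Omega$ is a CohFT for $T\in H$ (a \emph{shift}) and for $T\in zH[\![z]\!]$.

For a smooth projective variety $Y$, let $\Omega^Y_s$ be its Gromov-Witten CohFT shifted by $s$, and let $\mu_Y=\deg-\frac12\dim Y$. The fundamental solution $M=M_Y(s)$ is defined by
\[
\eta(Ma,b)=\eta(a,b)+\sum_{(d,m)\neq(0,0)}\frac{Q^d}{m!}\Big\langle a,s,\dots,s,\frac b{z-\psi}\Big\rangle_{0,m+2,d}.
\]
It is an isometry of the pairing $\eta(a(-z),b(z))$, and $J_Y(s)=M1=1+s/z+O(z^{-2})$. For $\xi\in H^2(Y)$ it satisfies (see \cite[Section 2.2]{IK})
\begin{equation}\label{eq:M}
\begin{gathered}
z\partial_aM=M(a\star),\qquad z\,\xi Q\partial_QM+\xi M=M(\xi\star),\\
\Big(z\partial_z+\mu_Y-\frac{c_1(Y)}z\Big)\circ M=M\circ\Big(z\partial_z+\mu_Y-\frac{(c_1(Y)+(1-\deg)s)\star}z\Big).
\end{gathered}
\end{equation}
The cone $\cL_Y$ consists of the points $zM_Y(s)v$, where $v$ has no negative powers of $z$ \cite{Giv04}. Our $z$ is the negative of the variable used for the cones in \cite{Koto}.

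\subsection{Homogeneity and Givental's action}
Let $\partial$ be an even derivation of $\Lambda$. It acts on $H$ through a basis in which $\eta$ and $1$ are constant. Let $\mu$ be a constant skew endomorphism with $\mu1=-\frac\varkappa21$, where $\varkappa\in\C$, and let $\cE\in H$. Set $\nabla=z\partial_z+\partial+\mu-z^{-1}\cE\star$ and, for constant $a_i$,
\[
(\Gr_\mu\Omega)(a)=(\deg+\partial)\,\Omega(a)-\sum_i\Omega(a_1,\dots,\mu a_i,\dots,a_n).
\]
A CohFT with unit is \emph{homogeneous for $\nabla$} if $\Gr_\mu\Omega=\iota_{z\nabla1}\Omega$, that is, if
\begin{equation}\label{eq:hom}
\Big(\Gr_\mu-\frac\varkappa2(2g-2+n)\Big)\Omega_{g,n}+(\iota_\cE\Omega)_{g,n}=0.
\end{equation}
We call $\cE$ the Euler vector. The shift by $s$ is again homogeneous, with Euler vector
\begin{equation}\label{eq:shift}
\cE+\big(1-\tfrac\varkappa2-\mu-\partial\big)s.
\end{equation}
Let $s$ be a formal variable with $\partial s=0$. Write $C_a(s)$ and $\cU(s)$ for multiplication by $a$ and by the Euler vector in the shifted theory. The case $(g,n)=(0,3)$ of \eqref{eq:hom} gives
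\begin{equation}\label{eq:flat}
\partial_a\cU=C_a-[\partial+\mu,C_a].
\end{equation}

Let $\eta'$ be a second constant pairing, and let $L\in\End(H)[\![z]\!]$ be even with $\eta(L(-z)a,L(z)b)=\eta'(a,b)$. Let $L^*\Omega$ be the sum over stable graphs, weighted by the inverse orders of their automorphism groups, with $\Omega$ at the vertices, $L(z)$ on the legs, and
\[
W(z,z')=\frac{L(z)L(z')^{t}-1}{z+z'}
\]
on the edges. Here $t$ is the adjoint, and $\eta$ turns operators into bivectors. This is a CohFT for $\eta'$, and the operation is invertible \cite{Teleman,PPZ}. We put
\[
L\cdot\Omega=L^*(T\Omega),\qquad T=z(L1-1),
\]
assuming that the sums involving $T$ converge. The next lemma is standard when $L(0)=1$ \cite{Teleman,PPZ}.

\begin{lemma}\label{lem:action}
Let $\Omega$ be homogeneous for $\nabla$. Suppose that $\nabla'=L^{-1}\nabla L$ has the form $z\partial_z+\partial+\mu'-\cU'/z$, where $\cU'$ is independent of $z$, and $\mu'$ is constant and $\eta'$-skew with $\mu'1\in\C1$. Then $L\cdot\Omega$ has unit $1$ and is homogeneous for $\nabla'$.
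\end{lemma}

\begin{proof}
Let $Z_h$ be the section of $\ft$ given by a point $h$. The comparison of $\psi$-classes at $h$ reads
\begin{equation}\label{eq:psi}
a(z)=\ft^*a(z)-[Z_h]\,\ft^*[a(z)/z]_+,
\end{equation}
where $[\ ]_+$ discards negative powers. Put $\widetilde\Omega=T\Omega$. Applying \eqref{eq:psi} at the points carrying $T$ gives
\[
\ft^*\widetilde\Omega(a)=\widetilde\Omega(a,L1),\qquad T(\iota_v\Omega)=\iota_{v+v(0)\star T/z}\widetilde\Omega.
\]
We also have $\Gr_\mu\widetilde\Omega=T(\Gr_\mu\Omega)+\iota_{(z\partial_z+\partial+\mu-1)T}\widetilde\Omega$. Hence $\Gr_\mu\widetilde\Omega=\iota_{z\nabla L1}\widetilde\Omega$. Since $\int_{\Mgn_{0,3+m}}\psi_4\cdots\psi_{3+m}=m!$, the product of $\widetilde\Omega$ is $a\star b\star(L(0)1)^{-1}$.

Fix $v\in H[\![z]\!]$. Let $C$ be multiplication by $L(0)v(0)$ in $\widetilde\Omega$. Then $C'=L(0)^{-1}CL(0)$ is multiplication by $v(0)$ in $L\cdot\Omega$. In the graph sum for $(L\cdot\Omega)(a,v)$, apply \eqref{eq:psi} at the vertex of the last leg. The result is a sum over stable graphs with $n$ legs, with terms of two kinds. In the first kind, $Lv$ is inserted at a vertex and all other $\psi$-classes are pulled back by $\ft$. In the second kind, the last point lies on a three-pointed sphere placed on a leg or an edge. The factor of that leg or edge becomes, respectively,
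\begin{gather*}
-C[L/z]_++W(z,0)CL(0)=\frac{LC'-CL}z=:\dot L,\\
-C[W/z]_+-[W/z']_+C+W(z,0)CW(0,z')=\frac{\dot L(z)L(z')^t+L(z)\dot L(z')^t}{z+z'}.
\end{gather*}
For $v=1$ we have $C=1$ and $\dot L=0$, which gives the unit axiom. For $v=z\nabla'1$ we have $C=-\cE\star$ and $C'=-\cU'$, so $\dot L=(z\partial_z+\partial)L+\mu L-L\mu'$. After push-forward by $\ft$, the first kind of term applies $\Gr_\mu$ to one vertex, and the second varies $L$ by $\dot L$. By the Leibniz rule their sum is $\Gr_{\mu'}(L\cdot\Omega)$.
\end{proof}

\subsection{Splitting into blocks}
For semisimple theories the next statement follows from \cite{Teleman}. We include a proof of the form we need. Its second half is modelled on the contractibility of the Ran space \cite{BD}.

\begin{proposition}\label{prop:split}
Let $\Omega$ be homogeneous. Let $H=H_1\oplus H_2$ be a constant orthogonal decomposition preserved by $\mu$ and by $\cU=\cE\star$. Suppose that $\ad\cU$ is invertible on the off-diagonal blocks. Then $\Omega_{g,n}(a)=0$ whenever $a_1\in H_1$ and $a_2\in H_2$. In particular, writing $1=1_1+1_2$, we have $\iota_{1_1}\Omega=0$.
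\end{proposition}

\begin{proof}
Suppose that $\cU(s)$ is block diagonal modulo terms of order $k$ in $s$. Then so is $C_a(s)$, which commutes with it. By \eqref{eq:flat}, $\cU(s)$ is block diagonal modulo order $k+1$. So all $C_a(s)$ are block diagonal, and all mixed genus-zero correlators vanish. Boundary strata span $H^*(\Mgn_{0,n})$, so the assertion holds for $g=0$.

Let $g\geq1$, and assume the assertion in lower genus. Put $x_k=\Omega_{g,n+k}(a,1_1,\dots,1_1)$. Let $Z_I$ be the divisor of curves with a rational tail carrying the markings $I$. By induction, $x_k$ pulls back to zero under every gluing map other than those of the $Z_I$. For $i>n$ put
\[
\alpha_i=\sum_{I\ni1,i}[Z_I]-\sum_{I\ni2,i}[Z_I].
\]
This class is compatible with pull-back under forgetting the other added points.

We claim that $\ft_*(x_k\alpha_{n+k})=x_{k-1}$. If $n+k\in I$ and $|I|\geq3$, the genus-zero case shows that $x_k|_{Z_I}$ is a pull-back under $\ft|_{Z_I}$. This map has one-dimensional fibers, so the push-forward is zero. The sets $I=\{1,n+k\}$ and $I=\{2,n+k\}$ contribute $x_{k-1}$ and $0$. This proves the claim. Hence
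\[
x_0=(\ft_k)_*(x_k\,\alpha_{n+1}\cdots\alpha_{n+k}).
\]

Let $U\subset\Mgn_{g,n}$ be the locus of curves with a smooth component of genus $g$. These components form a smooth family $C\to U$, with sections $s_1,s_2$ given by the first two markings. Over $U$, the product of the $\alpha_i$ is pulled back from the $k$-th external power of $[s_1]-[s_2]$ on the $k$-th fiber power of $C$. The class $[s_1]-[s_2]$ vanishes on the fibers. So its $k$-th external power lies in the $k$-th step of the Leray filtration, and is zero for $k>2\dim U$. By \cite[Corollaire 8.2.8]{Deligne}, the product of the $\alpha_i$ is then a sum of push-forwards from boundary divisors other than the $Z_I$. These are annihilated by $x_k$, so $x_0=0$.

Finally, $\Omega(a,1_1)$ is the pull-back by $\ft$ of $\Omega$ evaluated on the $H_1$-components of the $a_i$. Its push-forward vanishes.
\end{proof}

\section{Toric fibrations}\label{sec:fib}

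\subsection{Parameters}
Let $\pi\colon E\to B$ be a smooth morphism of smooth connected projective varieties with connected fiber $X$. Choose $\pi$-ample divisor classes $p_1,\dots,p_K$, with $K\geq1$. We weight a curve class $\beta$ by $q^\beta Q^{\pi_*\beta}$, where $q^\beta=\prod_aq_a^{p_a\cdot\beta}$. If the $p_a$ span the N\'eron-Severi space of $E$, this distinguishes curve classes modulo torsion.

Let $t$ be a finite set of further variables. Let $\tau\in H^*(E)[\![q,t]\!]$ have zero constant term and coefficients in the span of the algebraic classes. Let $\Bbbk$ be an algebraic closure of the fraction field of $\C[\![q,t]\!]$. Until the end of Section \ref{sec:main} we assume only the following.
\begin{itemize}
\item[\textbf{(A)}] For some connected finite \'etale Galois cover $\widetilde B\to B$, the restrictions of algebraic classes on $\widetilde E=E\times_B\widetilde B$ span $H^*(X)$.
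\item[\textbf{(S)}] The quantum product on $H^*(X,\Bbbk)$ at $(q,\tau|_X)$ is semisimple.
\end{itemize}

\begin{lemma}\label{lem:toric}
A toric fibration has finite monodromy and satisfies \textbf{(A)}. If the monodromy is trivial, then \textbf{(S)} holds when the $p_a$ span $H^2(X)$ and $\tau=\sum_jt_j\gamma_j$, where the $\gamma_j$ restrict to a basis of $H^*(X)$.
\end{lemma}

\begin{proof}
Since $h^{2,0}(X)=0$, the Hodge-Riemann form on the primitive part of $H^2(X,\Z)$ is definite. The monodromy preserves this form and fixes the ample class, so it is finite. Let $\widetilde B$ trivialize it. Then $H^2(\widetilde E,\Q)\to H^2(X,\Q)$ is onto, by the invariant cycle theorem \cite{Deligne}. It splits as a map of polarizable Hodge structures, so divisor classes map onto $H^2(X,\Q)$. These generate $H^*(X)$. The last assertion is the generic semisimplicity of the big quantum cohomology of a smooth projective toric variety \cite{Iritani}.
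\end{proof}

\subsection{The spectral cover}
Let $\bullet$ and $M^\vv$ be the quantum product and the fundamental solution of $E$ at $\tau$ and $Q=0$. Both count curves in fibers. They are therefore $H^*(B)$-linear and compatible with base change.

By \textbf{(A)} and the Leray-Hirsch theorem, $(H^*(\widetilde E,\Bbbk),\bullet)$ is free over $H^*(\widetilde B,\Bbbk)$. It reduces modulo $H^{>0}(\widetilde B)$ to the quantum cohomology of $X$. The primitive idempotents of that ring lift uniquely to idempotents $e_c$, $c\in\cC$, which form a basis. The $e_c$ are combinations of algebraic classes, because these form a subring that maps onto $H^*(X,\Bbbk)$ with nilpotent kernel. The Galois group $G$ permutes the $e_c$. Put
\[
\Sigma=(\widetilde B\times\cC)/G.
\]
The fiber of $\Sigma$ over $b$ is the set of primitive idempotents of $E_b$. Taking $G$-invariants gives a ring isomorphism
\[
H:=(H^*(E,\Bbbk),\bullet)\cong(H^*(\Sigma,\Bbbk),\cup),
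\]
which we use as an identification. Define $\Delta\in H^0(\Sigma,\Bbbk)$ by $\Delta_c^{-1}=\int_Xe_c$. The Poincar\'e pairing of $E$ is $\eta(a,b)=\int_\Sigma ab\,\vartheta$, where $\vartheta_c=\pi_*e_c$ has degree-zero part $\Delta_c^{-1}$. We put $\eta^0(a,b)=\int_\Sigma ab\,\Delta^{-1}$.

Expand the vertical Euler vector according to degree on $\Sigma$:
\[
\cE^\vv=c_1(T_\pi)+(1-\deg_E)\tau=u+\rho+\cdots,\qquad u\in H^0(\Sigma,\Bbbk),\quad\rho\in H^2(\Sigma,\Bbbk).
\]
Its $c$-component is $\pi_*(\cE^\vv\bullet e_c)/\pi_*e_c$. So all terms are algebraic, and $\rho$ is a combination of divisor classes. We will see later that $\rho=0$. By \emph{blocks} we mean the eigenspaces of $u$ on $H$.

\subsection{Weights and the operator $\Upsilon$}
Let $\phi_a$ be a homogeneous basis of $H^*(\Sigma)$. Put $\theta=\sum\theta^a\phi_a$ and $\Lambda=\Bbbk[\![Q,\theta]\!]$. We assign \emph{weights} as follows. A class in $H$ has its degree on $\Sigma$, the variable $z$ has weight $1$, and $\Bbbk$ has weight $0$. The monomial $Q^d$ has weight $c_1(B)\cdot d$, and $\theta^a$ has weight $1-\deg\phi_a$.

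Let $\partial$ be the weight derivation of $\Lambda$, and let $\wt=z\partial_z+\partial+\deg_\Sigma$. An operator $A$ has weight $m$ if $[\wt,A]=mA$. A sum whose terms have weights tending to infinity converges coefficientwise. Set
\[
\nabla^\vv=z\partial_z+\partial+\mu_E-\frac{\cE^\vv\bullet}z,\qquad
\nabla^0=z\partial_z+\partial+\mu_\Sigma-\frac{u+\rho}z.
\]

\begin{lemma}\label{lem:upsilon}
\begin{itemize}
\item[$(1)$] If $Y\in\End(H)(\!(z)\!)[\![Q,\theta]\!]$ has only positive weights and commutes with $\nabla^0$, then $Y=0$.
\item[$(2)$] There is a unique $\Upsilon\in\End(H)(\!(z)\!)$, equal to $1$ plus terms of positive weight, with $\nabla^\vv\Upsilon=\Upsilon\nabla^0$. It is $H^*(B)$-linear, and $\eta(\Upsilon(-z)a,\Upsilon(z)b)=\eta^0(a,b)$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $Y_m$ be the part of lowest weight. In weight $m-1$ the equation says that $Y_m$ is block diagonal. The block-diagonal part of the equation in weight $m$ is $(m-z^{-1}\ad\rho)Y_m=0$. Since $\ad\rho$ is nilpotent, $Y_m=0$.

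(2) On $\widetilde E$, the operator $\mu_E-\mu_\Sigma$ is $H^*(\widetilde B)$-linear. Its weights are therefore non-negative, and its part of weight zero is the matrix $\mu_X$ in the basis $e_c$. The diagonal entries of $\mu_X$ vanish by skewness. Let $P_c$ be the projections given by the idempotents of $X$ near $\tau|_X$. For $c\neq c'$, equation \eqref{eq:flat} for $X$ with $a=e_c$ gives
\[
P_c\mu_XP_{c'}=P_c(\partial_a\cU)P_{c'}=(u_c-u_{c'})(\partial_aP_c)P_{c'}.
\]
So the diagonal blocks of $\mu_X$ are zero. In weight $m$, the equation for $\Upsilon$ is
\[
z^{-1}[u,\Upsilon_{m+1}]=(m-z^{-1}\ad\rho)\Upsilon_m+\mu_X\Upsilon_m+(\text{terms in }\Upsilon_0,\dots,\Upsilon_{m-1}).
\]
Its block-diagonal part holds for $m=0$. For $m\geq1$ it determines the diagonal blocks of $\Upsilon_m$ from the other blocks. The off-diagonal part determines the off-diagonal blocks of $\Upsilon_{m+1}$. The recursion preserves $H^*(B)$-linearity.

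The operators $\nabla^\vv$ and $\nabla^0$ are compatible with $\eta$ and $\eta^0$. So $\Upsilon(-z)^t\Upsilon(z)-1$ commutes with $\nabla^0$, and it vanishes by (1).
\end{proof}

\section{Sections of toric fibrations}\label{sec:sections}

\subsection{The character $\chi$}
Let $f\colon S\to B$ be a smooth map from a closed connected oriented surface of genus $g$. A K\"ahler form of $E$ plus a large multiple of an area form of $S$ makes $f^*E$ symplectic. The deformation class does not depend on the choices. For distinct points $x_i\in S$ and classes $\gamma_i\in H^*(E_{f(x_i)})$, put
\[
\omega_f(\gamma_1,\dots,\gamma_n)=\sum_{\beta,m}\frac{q^\beta}{m!}\langle j_*\gamma_1,\dots,j_*\gamma_n,\tau,\dots,\tau\rangle^{f^*E}_{g,n+m,\beta}.
\]
Here $j$ is the inclusion of a fiber, and $\beta$ runs over the classes of degree one over $S$. Gromov compactness, applied to each $p_a$, shows that the sum lies in $\C[\![q,t]\!][q^{-1}]$. For disconnected $S$ we take the product over the components.

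We use three facts about symplectic Gromov-Witten invariants.
\begin{itemize}
\item[(a)] They are deformation invariant. So $\omega_f$ is invariant under homotopies of $f$ and under motions of the points, with parallel transport of the $\gamma_i$.
\item[(b)] They agree with the algebraic invariants for projective manifolds \cite{LT}. In particular, for a constant map from the sphere, the product formula \cite{Behrend2} gives $\omega_f(\gamma_1,\dots,\gamma_n)=\int_X\gamma_1\star\dots\star\gamma_n$.
\item[(c)] They satisfy the symplectic sum formula \cite{LR,IP}. We need the following case. Let $f$ be constant near an embedded circle, and let $f'$ be obtained by cutting along the circle and adding two constant discs. Then $\omega_f(\gamma)=\omega_{f'}(\gamma,[\text{diagonal of }X])$, with the two new insertions at the centers of the discs.
\end{itemize}
The sum formula is stated with invariants relative to the two fibers, here with contact order one. To obtain (c), first split off a constant sphere containing one $x_i$. This shows that an absolute insertion $\gamma$ equals a relative insertion $A\gamma$, for an operator $A$ depending only on $(X,q,\tau)$. By (b) with $n=2$, $A$ is an isometry. It therefore fixes the diagonal class. For a non-separating circle, take the sum with $X\times\PP^1$ along two fibers.

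\begin{proposition}\label{prop:chi}
There is a homomorphism $\chi\colon H_2(\Sigma,\Z)\to\Bbbk^\times$ with the following property. Let $n\geq1$, and let $e_i$ be a primitive idempotent of $E_{f(x_i)}$. If $f$ has a lift $\tilde f\colon S\to\Sigma$ with $\tilde f(x_i)=e_i$ for all $i$, then
\[
\omega_f(e_1,\dots,e_n)=\Delta^{g-1}\chi(\tilde f_*[S]).
\]
Otherwise $\omega_f(e_1,\dots,e_n)=0$.
\end{proposition}

\begin{proof}
Move $x_2$ towards $x_1$ along a path, and split off a constant sphere containing both. This gives $\omega_f(e_1,e_2,\dots)=\omega_f(e_1\star e_2',\dots)$, where $e_2'$ is the transport of $e_2$. Since $e_1=e_1\star e_1$, we may also double an insertion and carry one copy around any loop. So $\omega_f$ vanishes unless the lift exists. In that case $\chi(\tilde f):=\Delta^{1-g}\omega_f(e_1,\dots,e_n)$ depends only on $\tilde f$.

Extend $\chi$ multiplicatively to disconnected surfaces. It is homotopy invariant, and equals $1$ on constant spheres. The diagonal class is $\sum_c\Delta_ce_c\otimes e_c$, so (c) says that $\chi$ is invariant under surgery. By Morse theory, $\chi$ is a multiplicative invariant of oriented bordism. The bordism group is $H_2(\Sigma,\Z)$. In particular, the values of $\chi$ are invertible.
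\end{proof}

\subsection{The leading term}\label{subsec:leading}
From now on we normalize the theory of $\Sigma$ as follows. A class $\tilde d$ over $d\in H_2(B,\Z)$ is weighted by $\chi(\tilde d)Q^d$. The genus-$g$ classes are multiplied by $\Delta^{g-1}$, and the pairing is $\eta^0$. The symbols $\Omega^\Sigma_s$, $M_\Sigma(s)$ and $\cL_\Sigma$ refer to this normalization.

We grade maps $H^{\otimes n}\to H^*(\Mgn_{g,n})\otimes\Lambda$ by the eigenvalues of
\[
\mathsf e=\Gr_{\mu_\Sigma}-\tfrac12(2g-2+n)\dim B,
\]
which we call the \emph{excess}. The dimension axiom says that $\Omega^\Sigma_\theta$ has excess zero. If $v$ has weight $m$, then $\iota_v$ raises the excess by $m-1$. The excess is bounded for fixed $(g,n)$ and a fixed monomial in $(Q,\theta)$. Hence translations by vectors of weights greater than $1$ converge.

\begin{proposition}\label{prop:leading}
The difference $\Omega^E_{\tau+\theta}-\Omega^\Sigma_\theta$ has only terms of positive excess.
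\end{proposition}

\begin{proof}
Since $\theta$ has weight $1$, we may set $\theta=0$. We argue as in \cite{Man2}. Write $E_{g,n,\beta}$ and $B_{g,n,d}$ for the stacks of stable maps. The map $\varpi\colon E_{g,n+m,\beta}\to B_{g,n,d}$ factors through the stack $\mathfrak N$ of $(n+m)$-pointed prestable maps to $B$. The stabilization $\mathfrak N\to B_{g,n,d}$ is flat and compatible with virtual classes \cite{Behrend1,Costello}. Since $\pi$ is smooth, the sequence $0\to T_\pi\to T_E\to\pi^*T_B\to0$ gives a compatible perfect obstruction theory for $E_{g,n+m,\beta}\to\mathfrak N$. By \cite{Man1} we obtain a bivariant class $\varpi^!$ with
\[
\varpi^![B_{g,n,d}]^\vir=[E_{g,n+m,\beta}]^\vir.
\]

Pass to the \'etale cover $\mathcal M\to B_{g,n,d}$ of degree $|G|^n$ on which the marked points are lifted to $\widetilde B$. There the insertion $a_i\in H$ becomes $\sum_ca_{i,c}e_c$, with $a_{i,c}\in H^*(\widetilde B,\Bbbk)$. By the projection formula, the push-forward to $\mathcal M$ of the class defining $\Omega^E_\tau(a)$ is
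\[
\sum_{c_1,\dots,c_n}\prod_i\mathrm{ev}_i^*a_{i,c_i}\cap\big(\zeta_{c_1\dots c_n}\cap[\mathcal M]^\vir\big).
\]
Here $\zeta_{c_1\dots c_n}$ is an operational Chow class. It is defined by applying $\varpi^!$, capping with algebraic representatives of the $e_{c_i}$ and of $m$ copies of $\tau$, pushing forward, and summing with coefficients $q^\beta/m!$. Its part of codimension $k$ contributes terms of excess $k$. For $k<0$ this part vanishes, by dimension. For $k=0$ it is a locally constant function, which can be evaluated by restriction to a point $f\colon C\to B$.

If $C$ is smooth, the fiber of $\varpi$ is the space of stable maps to $f^*E$ of degree one over $C$, with the first $n$ points in the given fibers. So the value is $\omega_f(e_{c_1},\dots,e_{c_n})$. If $C$ is nodal, apply the splitting of the virtual class at the nodes \cite{Behrend1}. The relative obstruction theories for $C$ and for its normalization differ by one copy of $T_\pi$ at each node. So the value is $\omega$ of the normalization, with the diagonal of $X$ inserted at each node.

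By Proposition \ref{prop:chi}, the value is $\Delta^{g-1}\chi(\tilde f_*[C])$ if $f$ has a lift $\tilde f$ through the $n$ prescribed points of $\Sigma$, and zero otherwise. The locus in $\mathcal M\times\cC^n$ where the lift exists is an \'etale cover of degree $|G|^n$ of $\coprod_{\tilde d}\Sigma_{g,n,\tilde d}$, and the virtual classes agree. So the part of excess zero is $\Omega^\Sigma_0$.
\end{proof}

\section{Mirror theorem for toric fibrations}\label{sec:main}

\subsection{Main theorem}
Put $\overline M(\theta)=(M^\vv)^{-1}M_E(\tau+\theta)$.

\begin{theorem}\label{thm:main}
Assume \textbf{(A)} and \textbf{(S)}. Then $\rho=0$ and $\overline M\in\End(H)[z^{-1}][\![Q,\theta]\!]$. There exist $\sigma\in H[\![Q,\theta]\!]$ and $L\in\End(H)[\![z,Q,\theta]\!]$, where $\sigma-\theta$ has weights greater than $1$ and $L-1$ has positive weights, such that
\begin{equation}\label{eq:main}
\overline M(\theta)\,L=\Upsilon\,M_\Sigma(\sigma)\qquad\text{and}\qquad L\cdot\Omega^E_{\tau+\theta}=\Omega^\Sigma_\sigma.
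\end{equation}
\end{theorem}

We prove this in the next three subsections. Write $\Omega=\Omega^E_{\tau+\theta}$, and write $\star$ for its product.

\subsection{Birkhoff factorization}\label{subsec:birkhoff}
The divisor equation gives $\partial\Omega=\iota_{c_1(B)+(1-\deg_\Sigma)\theta}\Omega$. Combined with the dimension axiom for $E$, this shows that $\Omega$ is homogeneous for
\[
\nabla=z\partial_z+\partial+\mu_E-z^{-1}\big(\cE^\vv+(\deg_\Sigma-\deg_E)\theta\big)\star.
\]
By \eqref{eq:M}, both $M_E\nabla M_E^{-1}$ and $M^\vv\nabla^\vv(M^\vv)^{-1}$ equal $z\partial_z+\partial+\mu_E-c_1(T_\pi)/z$. Hence $\overline M\nabla=\nabla^\vv\overline M$.

Let $\xi$ be an ample class on $B$, and put $\mathsf d=\xi Q\partial_Q+\sum\theta^a\partial_{\theta^a}$. Since $M^\vv$ commutes with $\xi$, equation \eqref{eq:M} gives
\[
(\mathsf d+z^{-1}\ad\xi)\overline M=z^{-1}\overline M\,\big(((\xi+\theta)\star)-\xi\big),\qquad\overline M|_{Q=\theta=0}=1.
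\]
This determines $\overline M$ recursively. Indeed, the last factor vanishes at $Q=\theta=0$, and the operator on the left is invertible on the coefficient of each non-constant monomial. That operator preserves weights. By Proposition \ref{prop:leading}, $\star$ is the product of $\Omega^\Sigma_\theta$ plus terms of positive weight. Therefore $\overline M$ is $M_\Sigma(\theta)$ plus terms of positive weight. In particular its coefficients are polynomial in $z^{-1}$.

Factor $M_\Sigma(\theta)^{-1}\Upsilon^{-1}\overline M$ into negative and non-negative powers of $z$, by induction on the weight. This gives
\[
\Upsilon^{-1}\overline M=M'L^{-1},\qquad M'=1+M'_1z^{-1}+O(z^{-2}),\qquad L\in\End(H)[\![z,Q,\theta]\!],
\]
where $M'-M_\Sigma(\theta)$ and $L-1$ have positive weights. Since $\overline M$ and $\Upsilon$ are isometries, $L(-z)^tL(z)=M'(-z)^tM'(z)$. Comparing powers of $z$ shows that both sides equal $1$. So $L$ is an isometry from $\eta^0$ to $\eta$.

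Now put $\nabla'=L^{-1}\nabla L=M'^{-1}\nabla^0M'$. The first expression has at most a simple pole at $z=0$. Expanding the second at $z=\infty$ gives
\[
\nabla'=z\partial_z+\partial+\mu_\Sigma-\cU'/z,\qquad\cU'=u+\rho+M'_1-[\wt,M'_1].
\]
The equation $\nabla^0M'=M'\nabla'$ reads
\[
z^{-1}[u,M']=[\wt,M']-z^{-1}\rho M'+z^{-1}M'(\cU'-u).
\]
It expresses the commutator of $u$ with the part of $M'$ of weight $m$ through the parts of lower weight. By induction, $M'$ and $\cU'$ are block diagonal. Set $\sigma=M'_11$. Then $\sigma-\theta$ has weights greater than $1$, and $\cU'1=u+\rho+(1-\wt)\sigma$.

\subsection{The grading equation}\label{subsec:grading}
Let $\Omega'=L\cdot\Omega$. This converges, because $z(L1-1)$ has weights greater than $1$. Every edge and every translation term in the graph sum raises the excess. So $\Omega'-\Omega^\Sigma_\theta$ has positive excess. By Lemma \ref{lem:action}, $\Omega'$ has unit $1$ and is homogeneous for $\nabla'$.

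The operator $\cU'-u$ has weights at least $1$, so it is nilpotent modulo $(Q,\theta)$. Hence Proposition \ref{prop:split} applies to each block and its complement. It gives $\iota_u\Omega'=0$.

Let $\Omega''$ be the shift of $\Omega'$ by $\theta-\sigma$. Then $\Omega''-\Omega^\Sigma_\theta$ has positive excess and $\iota_u\Omega''=0$. By \eqref{eq:shift}, the Euler vector of $\Omega''$ is $u+\rho$. So \eqref{eq:hom} becomes
\begin{equation}\label{eq:graded}
\mathsf e\,\Omega''+\iota_\rho\Omega''=0.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}
We first show that $\rho=0$. The part of \eqref{eq:graded} of excess zero is $\iota_\rho\Omega^\Sigma_\theta=0$. Let $C\to\Sigma$ be a non-constant map from a smooth projective curve. Apply this equation to the family $E\times_BC\to C$, which also satisfies \textbf{(A)} and \textbf{(S)}. Its spectral cover $\Sigma\times_BC$ has $C$ as a component. The degree-one invariant of $C$ in genus $g(C)$ with three point insertions is $1$. So the divisor equation gives $\chi([C])\int_C\rho=0$. Since $\chi$ never vanishes, $\rho$ is numerically trivial. It is a combination of divisor classes, so $\rho=0$.

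Now \eqref{eq:graded} says that $\Omega''$ has excess zero. Hence $\Omega''=\Omega^\Sigma_\theta$ and $\Omega'=\Omega^\Sigma_\sigma$. This is the second identity in \eqref{eq:main}.

It follows that $\cU'$ is multiplication by $u+(1-\wt)\sigma$ in $\Omega^\Sigma_\sigma$. So \eqref{eq:M} gives $\nabla^0M_\Sigma(\sigma)=M_\Sigma(\sigma)\nabla'$. Then $M'M_\Sigma(\sigma)^{-1}-1$ commutes with $\nabla^0$ and has positive weights. By Lemma \ref{lem:upsilon}, $M'=M_\Sigma(\sigma)$, which is the first identity. \qed

\subsection{Lagrangian cones and reconstruction}\label{subsec:cones}
The series $M^\vv$ and $\Upsilon$ run in opposite directions, so $\sfF$ is applied in two steps. Let $x$ be further formal variables, and let $\theta\in H[\![Q,x]\!]$ have zero constant term. Let $v\in H[\![z,Q,x]\!]$ have invertible constant term. We record the point $I=zM_E(\tau+\theta)v$ of $\cL_E$ by
\[
(M^\vv)^{-1}I=z\overline M(\theta)v\in H(\!(z)\!)[\![Q,x]\!].
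\]
By \eqref{eq:main}, $\sfF I=zM_\Sigma(\sigma(\theta))L^{-1}v$. The Jacobian of $\sigma$ at the origin is unipotent, by weights. So $\sfF$ maps these points bijectively onto the points of $\cL_\Sigma$ whose parameter has the same constant term as $\sigma$. This is the meaning of Theorem \ref{thm:intro} (1).

Extending scalars to $\Bbbk$ does not change membership in $\cL_E$. Indeed, $\theta$ is found order by order in $(Q,x)$ from the vanishing of the $z^0$-coefficient of $\overline M(\theta)^{-1}(M^\vv)^{-1}I$. This involves division only by the constant term of $v$. If that term is $1$ modulo $(q,t)$, then $\theta$ and $v$ are defined over any complete extension of the Novikov ring over which $I$ and $\tau$ are defined.

\begin{proof}[Proof of Corollary \ref{cor:intro}]
The fiber-class invariants give $M^\vv$ and, by Lemma \ref{lem:upsilon}, $\Upsilon$. The operators $\overline M$ and $L$ are the Birkhoff factors of $\Upsilon M_\Sigma(\sigma)$. The condition $\overline M1=1+\theta/z+O(z^{-2})$ determines $\sigma$ by induction on the weight. This gives $M_E(\tau+\theta)$. Inverting the graph sum and the translation in \eqref{eq:main} gives $\Omega^E_{\tau+\theta}$. In the resulting power series put $\theta=-\tau$. The descendant invariants then follow from the ancestor-descendant relation \cite[Appendix 2]{CG}.
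\end{proof}

\section{Toric bundles and Fourier transforms}\label{sec:git}

\subsection{Statement}
Let $(\LL^\vee,D,\omega)$ be smooth toric data in the sense of \cite{Koto}, with projective quotient. Let $V_1,\dots,V_N$ be any vector bundles on $B$, of ranks $r_i\geq1$, and let $E$ be the fiberwise quotient of $V=\bigoplus V_i$. We take the $p_a$ to be characters in the interior of the chamber of $\omega$ that form a basis of $\LL^\vee\otimes\Q$.

Let $\cP$ be the ring of $H^*(B)$-valued polynomials in $y\in\LL\otimes\C$. Let $\kappa\colon\cP\to H^*(E)$ be the Kirwan map. Put $D_i=D_i(y)$ and $R_i(a)=\prod_\delta(a+\delta)$, where $\delta$ runs over the Chern roots of $V_i$. Koto's transform is
\[
\widehat f=\sum_{\ell\in\LL}q^\ell\,\kappa\left(f(y+\ell z)\prod_i\frac{\prod_{k\leq0}R_i(D_i+kz)}{\prod_{k\leq D_i(\ell)}R_i(D_i+kz)}\right).
\]

Let $\Crit$ be the set of $c\in\LL\otimes\Bbbk$ such that all $c_i:=D_i(c)$ are non-zero and $\prod_ic_i^{r_iD_i(\ell)}=q^\ell$ for all $\ell$. It is the generic fiber of the map $c\mapsto q$, whose logarithmic differential is the quadratic form $h_c(y)=\sum_ir_iD_i(y)^2/c_i$. So $\Crit$ is finite and reduced, and each $h_c$ is non-degenerate. With $B_m$ the Bernoulli numbers, put
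\begin{gather*}
\gamma_a(s)=\frac{(a+s)\log(1+s/a)-s}z+\frac12\log\Big(1+\frac sa\Big)+\sum_{m\geq2}\frac{B_m}{m(m-1)}\Big(\frac z{a+s}\Big)^{m-1},\\
\varphi_c(y)=\exp\Big(-\sum_{i,\delta}\gamma_{c_i}\big(D_i(y-c)+\delta\big)\Big),\\
\sfG_cf=\exp\big(\tfrac z2h_c^{-1}(\partial_y)\big)\big(e^{h_c(y-c)/2z}\varphi_cf\big)\big|_{y=c}.
\end{gather*}
Thus $\sfG_cf$ is the normalized stationary phase expansion of $\int\varphi_cf\,dy$, as in \cite{Brown,IK}. If we give $y-c$ weight $\frac12$, then $e^{h_c(y-c)/2z}\varphi_c-1$ has positive weights. So the expansion is well defined. For $f\in\Bbbk[y]$ it equals $f(c)$ plus terms of positive weight.

The fiber-class invariants of $E$ are the equivariant invariants of $X$, evaluated at the Chern roots. So the equivariant mirror theorem for toric manifolds \cite{Giv98,CCIT} gives a mirror map $\tau=\tau(q)$ with $\widehat1\in M^\vv H^*(E)[z][\![q]\!]$. It is a universal series in the $p_a$ and the Chern classes. We use this $\tau$.

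\begin{theorem}\label{thm:git}
Conditions \textbf{(A)} and \textbf{(S)} hold, and $\Sigma=B\times\cC$ for a subset $\cC\subset\Crit$. There are $a_c\in\Bbbk^\times$ such that
\[
(\sfF\widehat f\,)_c=a_c\,\sfG_cf\quad(f\in\cP),\qquad\chi_c(d)=\prod_ic_i^{-c_1(V_i)\cdot d}.
\]
Let $f\in\cP[z^{\pm1}][\![Q,x]\!]$ satisfy $f|_{Q=x=0}=z$. Then $\widehat f\in\cL_E$ if and only if, for every $c\in\cC$, the series $\sfG_cf$ lies on $\cL_B$ with Novikov variable $\chi_c(d)Q^d$. This holds if $V^\vee$ is globally generated and $f$ is a point of the equivariant cone of $V$, polynomial in the equivariant parameters $\lambda_i$, evaluated at $\lambda_i=D_i(y)$.
\end{theorem}

The last assertion is the non-equivariant form of Koto's theorem. For the equivariant form, replace $B$ by $B\times(\PP^m)^N$ and twist $V_i$ by $\cO(-1)$ from the $i$-th factor. Then set the new Novikov variables to zero and let $m\to\infty$.

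\subsection{Proof of Theorem \ref{thm:git}}
\emph{Semisimplicity.} Put $\Pi_\ell=\prod_{i:D_i(\ell)>0}\prod_{k=0}^{D_i(\ell)-1}R_i(D_i-kz)$. Each of the maps $\Theta f=\widehat f$ and $\Theta f=\sfG_cf$ satisfies
\begin{equation}\label{eq:diff}
\Theta\big(\Pi_\ell\,f(y-\ell z)\big)=q^\ell\,\Theta(\Pi_{-\ell}f).
\end{equation}
For the first, shift the summation index. For the second, use the identity $\gamma_a(s)-\gamma_a(s-z)=\log(1+s/a)$ and the translation invariance of formal Gaussian integrals.

Put $\Phi f=(M^\vv)^{-1}\widehat f$ and $P_a=p_a+q_a\partial_{q_a}\tau$. By \eqref{eq:M}, $\Phi(p_af)=(zq_a\partial_{q_a}+P_a\bullet)\Phi f$. So $\Phi$ maps $\cP$ into $H^*(E)[z][\![q]\!]$, and $\Phi f=f(P)\bullet\Phi1$ at $z=0$. Since $\Phi\equiv\kappa$ modulo $q$, the element $\Phi1|_{z=0}$ is invertible, and the $P_a$ generate $H$ over $H^*(B,\Bbbk)$.

The quotient is projective, so some $\ell$ has all $D_i(\ell)>0$. Hence the polynomials $\Pi_\ell-q^\ell\Pi_{-\ell}$, taken modulo $z$ and $H^{>0}(B)$, generate the ideal of $\Crit$. By \eqref{eq:diff}, the quantum cohomology of $X$ is a quotient $\Bbbk^\cC$ of $\Bbbk^{\Crit}$. This proves \textbf{(S)}, and \textbf{(A)} holds with $\widetilde B=B$.

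\emph{The transformation.} Let $\Psi_cf=(\Upsilon^{-1}\Phi f)_c$. It satisfies \eqref{eq:diff}. For $f\in\Bbbk[y]$ it equals $a_cf(c)$ plus terms of positive weight, where $a_c\neq0$. For any $H^*(B)(\!(z)\!)$-linear solution of \eqref{eq:diff}, the part of lowest weight on $\Bbbk[y]$ kills the ideal of $\Crit$. So that part is a combination of evaluations at points of $\Crit$. By successive approximation,
\[
\Psi_c=\sum_{c'\in\Crit}m_{c'}\sfG_{c'}
\]
for unique $m_{c'}\in H^*(B,\Bbbk)(\!(z)\!)$ of non-negative weights.

Let $\mathsf D=z\partial_z+\deg_B+y\partial_y-\frac12\dim X-z^{-1}\sum_i(r_iD_i+c_1(V_i))$. Then
\[
\Psi_c\mathsf D=(\wt-u_c/z)\Psi_c,\qquad\sfG_{c'}\mathsf D=\Big(\wt-\sum_ir_ic_i'/z\Big)\sfG_{c'}.
\]
The first identity follows from $\widehat{\mathsf Df}=(z\partial_z+\deg_E-\frac12\dim X-c_1(T_\pi)/z)\widehat f$, together with \eqref{eq:M} and Lemma \ref{lem:upsilon}. The second follows from $(z\partial_z+(a+s)\partial_s)\gamma_a=s/z+\frac12$ and integration by parts. Hence $\wt m_{c'}=z^{-1}(u_c-\sum_ir_ic_i')m_{c'}$. If $m_{c'}\neq0$, its lowest weight shows that the scalar factor vanishes. So every $m_{c'}$ has weight zero, and $\Psi_c=a_c\sfG_c$.

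\emph{Points on the cone of $V$.} Let $f$ be as in the last assertion. The quantum Riemann-Roch theorem \cite{CG} says that $\exp(-\sum_{i,\delta}\gamma_{\lambda_i}(\delta))f$ lies on $\cL_B$ with Novikov variable $Q^d\prod_i\lambda_i^{-c_1(V_i)\cdot d}$. Its coefficients are Laurent polynomials in $\lambda$. So we may put $\lambda_i=D_i(y)$ and expand at $y=c$.

The series $A(y)=e^{h_c(y-c)/2z}\varphi_cf$ is obtained from this point by multiplying by $\prod_i(D_i/c_i)^{-c_1(V_i)/z}$ and by a scalar of the form $e^{a(y)/z+b(y)}$. By the divisor, string and dilaton equations, $A(y)$ lies on $\cL_B$ with Novikov variable $Q^d\prod_ic_i^{-c_1(V_i)\cdot d}$.

For any family $A$ on a Givental cone, the vectors $z\partial_{y_a}\partial_{y_b}A$ are tangent to the cone \cite{Giv04}. So the formal flow $\exp(\frac{\epsilon z}2h_c^{-1}(\partial_y))$ keeps the family on the cone. At $y=c$ each coefficient is polynomial in $\epsilon$, by weights. Putting $\epsilon=1$ shows that $\sfG_cf$ lies on the same cone.

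\emph{The character.} A complex vector bundle on a surface is determined by its rank and degree. So Section \ref{sec:sections} gives $\chi_c(d)=\prod_is_i^{-c_1(V_i)\cdot d}$, where $s_i$ is the value for $B=\PP^1$ with $V_i=\cO(-1)\oplus\cO^{r_i-1}$ and the other $V_j$ trivial. In that case $V$ and $E$ are toric. Let $\xi$ be the point class of $\PP^1$, and put
\[
f=z\sum_{d\geq0}Q^d\frac{\prod_{k=0}^{d-1}(D_i-\xi-kz)}{\prod_{k=1}^d(\xi+kz)^2}.
\]
By the toric mirror theorem, $f$ and $\widehat f$ lie on the cones of $V$ and $E$. So $\sfG_cf=zM_{\PP^1}(s)v$ with Novikov variable $s_iQ$, and $s\equiv0$ modulo $Q$ by weights. The coefficient of $Q\xi z^{-2}$ is $-2c_i$ on the left and $-2s_i$ on the right. Hence $s_i=c_i$.

The remaining assertions now follow from Section \ref{subsec:cones}. \qed

\end{document}
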